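\documentclass{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[T1]{fontenc}
\usepackage[margin=1in]{geometry}
\usepackage{titlesec}
\usepackage[hidelinks]{hyperref}

\DeclareMathOperator{\Hess}{Hess}
\DeclareMathOperator{\SO}{SO}
\DeclareMathOperator{\diag}{diag}
\DeclareMathOperator{\area}{area}
\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\F}{\mathbb{F}}
\newcommand{\T}{\mathbb{T}}
\newcommand{\eps}{\varepsilon}

\theoremstyle{plain}
\newtheorem{que}{Question}
\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{defi}[thm]{Definition}

\titleformat{\section}[block]{\centering\Large\bfseries}{\thesection}{1em}{}

\title{Inscriptions on the Sphere and in Variable Curvature}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
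\maketitle

\begin{abstract}
We prove that every $C^1$ Jordan curve on the round two-sphere inscribes every cyclic quadrilateral. The case of rectangles settles a conjecture of Naseri Sadr, and the general case completes the cyclic inscription theorem for surfaces of constant curvature. We then show that constant curvature is necessary. In a Cartan--Hadamard surface of non-constant curvature, the rectangles that inscribe in all smooth Jordan curves are exactly those whose diagonals meet at the angle $\pi/3$, $\pi/2$, or $2\pi/3$.
\end{abstract}

\section{Introduction}
Greene and Lobb proved that a smooth Jordan curve in the plane contains the vertices of a similar copy of any given rectangle \cite{GLrect}, and then of any given cyclic quadrilateral \cite{GLcyclic}. Later work, such as \cite{AI,AI2,Barber,GLmeasure}, treats rougher curves in the plane. Naseri Sadr \cite{NS} changed the geometry instead. He proved the cyclic theorem in the hyperbolic plane $\mathbb H$. On the round sphere $S^2$ he obtained rectangles, provided that the curve is disjoint from its antipodal image, and he conjectured that this hypothesis is unnecessary. He left open the other cyclic quadrilaterals on $S^2$, and asked what happens when the curvature is non-positive but variable.

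We solve the spherical problem for all cyclic quadrilaterals, and we determine exactly which rectangles survive in variable non-positive curvature. The following definition is that of \cite{NS}, where the angles are written as $(0,\theta,\varphi_1,\varphi_2+\theta)$.

\begin{defi}\label{def}
A type is a quadruple $\alpha$ of angles $\alpha_1<\alpha_2<\alpha_3<\alpha_4<\alpha_1+2\pi$. Four distinct points of a Riemannian surface $\Sigma$ form a cyclic quadrilateral of type $\alpha$, with center $x$ and radius $\Vert v\Vert$, if
\[
p_k=\exp(x,e^{i\alpha_k}\cdot v),\qquad k=1,\dots,4,
\]
for some $v\in T_x\Sigma$. If $\Sigma$ is non-orientable, either orientation of $T_x\Sigma$ may be used. The type $(0,\theta,\pi,\pi+\theta)$ gives a rectangle of type $\theta$; its diagonals are the two geodesic segments through $x$ that join opposite vertices. A curve inscribes a quadrilateral if it contains the four vertices.
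\end{defi}

Surfaces are connected, and a $C^1$ or smooth Jordan curve is an embedded circle of that class.

\begin{thm}\label{sphere}
Every $C^1$ Jordan curve in $S^2$ inscribes a cyclic quadrilateral of every type.
\end{thm}

For rectangles, this proves Conjecture 1 of \cite{NS}. Put $\zeta_k=e^{i\alpha_k}$. The quadrilaterals of type $\alpha$ on the unit sphere in $\C\times\R$ are the images under $\SO(3)$ of
\begin{equation}\label{model}
p_k=(\sin(r)\,\zeta_k,\ \cos (r)),\qquad 0<r<\pi.
\end{equation}
These are all the similar copies of $(\zeta_1,\dots,\zeta_4)$ that lie on the sphere. So Theorem \ref{sphere} also says that a $C^1$ Jordan curve on a round sphere in $\R^3$ contains the vertices of a similar copy of every Euclidean cyclic quadrilateral.

\begin{cor}\label{constant}
In a complete surface of constant curvature, every null-homotopic $C^1$ Jordan curve inscribes a cyclic quadrilateral of every type.
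\end{cor}
\begin{proof}
The curve lifts homeomorphically to the universal cover, which is $S^2$, $\R^2$, or $\mathbb H$ up to scale. Apply Theorem \ref{sphere}, \cite{GLcyclic}, or the hyperbolic theorem of \cite{NS}, and project. The last two results pass from smooth to $C^1$ curves by Lemma \ref{shrink}, and the normalization $\alpha_3-\alpha_1\leq\pi$ of \cite{NS} is achieved by a cyclic relabeling.
\end{proof}

Our second theorem is a converse. Recall that a Cartan--Hadamard surface is complete, simply connected, and non-positively curved; all its geodesics are minimizing.

\begin{thm}\label{variable}
Let $\Sigma$ be a complete Riemannian surface of non-constant curvature, and let $\theta\in(0,\pi)$.
\begin{enumerate}
\item[(a)] If $\theta\notin\{\frac\pi3,\frac\pi2,\frac{2\pi}3\}$, then $\Sigma$ contains arbitrarily small smooth Jordan curves that inscribe no rectangle of type $\theta$ with minimizing diagonals.
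\item[(b)] If $\Sigma$ is Cartan--Hadamard, then all its smooth Jordan curves inscribe a rectangle of type $\theta$ if and only if $\theta\in\{\frac\pi3,\frac\pi2,\frac{2\pi}3\}$.
\end{enumerate}
\end{thm}

Thus Question 1 of \cite{NS} has a negative answer. In the plane, the exceptional angles give the square and the rectangle of aspect ratio $\sqrt3$, which are the cases reached by the topological methods of Hugelmeyer \cite{Hug} and Feller and Golla \cite{FG}. The positive half of (b) is their argument transplanted to $\Sigma$. The new point is that no other angle survives.

\begin{cor}
A complete simply connected surface has constant curvature if and only if each of its smooth Jordan curves inscribes rectangles of all types with minimizing diagonals.
\end{cor}
\begin{proof}
Combine Corollary \ref{constant} with Theorem \ref{variable}(a). On $S^2$, a rectangle of radius $r>\pi/2$ is, after relabeling, a rectangle of the same type and of radius $\pi-r$ about the antipodal center.
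\end{proof}

The arguments in \cite{GLcyclic,NS} use a symplectic map that sends one diagonal of a quadrilateral to the other. No such map is globally defined on $S^2\times S^2$, so we work with all four vertices at once. From \cite{GLrect,GLcyclic,NS} we keep the ideas of using a weighted sum of area forms and of removing degenerate quadrilaterals by surgery. The contradiction will come from Oh's formula \cite{Oh} for the square of the Floer differential, which turns into an impossible divisibility between Laurent polynomials.

Section 2 contains the proof of Theorem \ref{sphere}, and Section 3 the proof of Theorem \ref{variable}. Section 4 records what remains open.

\section{Inscriptions in the Round Sphere}
We begin with a limiting argument that will be used several times.

\begin{lem}\label{shrink}
Suppose Jordan curves $\gamma_n$ converge in $C^1$ to a $C^1$ Jordan curve $\gamma$, metrics $g_n$ converge smoothly to a metric, and types $\alpha^n$ converge to a type $\alpha$. If $\gamma_n$ inscribes a quadrilateral of type $\alpha^n$ and radius $r_n$ for $g_n$, then $r_n$ is bounded away from $0$.
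\end{lem}
\begin{proof}
Otherwise a subsequence of the quadrilaterals shrinks to a point of $\gamma$. Magnify a chart by $1/r_n$. The curves subconverge to a line, and the quadrilaterals subconverge to four distinct points of a circle on that line, which is absurd.
\end{proof}

On $S^2$ the radii also stay away from $\pi$, as one sees from the antipodal center. In $\R^2$ and $\mathbb H$ they are bounded above. So in these three surfaces the existence of an inscription passes to the limit.

To prove Theorem \ref{sphere} we may therefore assume that $\gamma$ is smooth and that $\zeta_{k+1}\neq-\zeta_k$ for all $k$ modulo $4$. For the rest of this section, suppose that $\gamma$ inscribes no quadrilateral of type $\alpha$.

\subsection{A Lagrangian of quadrilaterals}
The diagonals of $(\zeta_1,\dots,\zeta_4)$ cross at a point
\[
\zeta_0=\lambda_1\zeta_1+\lambda_3\zeta_3=\lambda_2\zeta_2+\lambda_4\zeta_4,\qquad \lambda_k>0,\quad \lambda_1+\lambda_3=\lambda_2+\lambda_4=1.
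\]
Let $s_k=(-1)^{k+1}$, and let $\omega_k$ be the area form of the $k$th factor of $X=(S^2)^4$. We give $X$ the symplectic form $\Omega=\sum s_k\lambda_k\omega_k$. The torus $\T=\gamma^4$ is Lagrangian. The diagonal action of $\SO(3)$ has moment map $\Phi=\sum s_k\lambda_kp_k$, and we put $Z=\Phi^{-1}(0)$. The quotient $Z/\SO(3)$ is a polygon space as in \cite{KM}.

Any invariant four-dimensional submanifold contained in $Z$, on which the action is free, is Lagrangian. Indeed, the three orbit directions are $\Omega$-orthogonal to $\ker d\Phi$. One example is the set $L_\alpha\cong\SO(3)\times(0,\pi)$ of quadrilaterals \eqref{model} and their rotations. By assumption, $L_\alpha\cap\T=\emptyset$. We will join the two ends of $L_\alpha$ to obtain a closed Lagrangian.

For $p\in Z$, let $m=\lambda_1p_1+\lambda_3p_3=\lambda_2p_2+\lambda_4p_4$ and $\rho=\sqrt{1-\Vert m\Vert^2}$. Then
\[
\rho^2=\lambda_1\lambda_3\Vert p_1-p_3\Vert^2=\lambda_2\lambda_4\Vert p_2-p_4\Vert^2.
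\]
If $\rho>0$, let $\upsilon$ and $\upsilon'$ be the unit vectors along $p_3-p_1$ and $p_4-p_2$. We have
\begin{equation}\label{chords}
p_k=m+c_k\rho\,\upsilon\quad(k\text{ odd}),\qquad p_k=m+c_k\rho\,\upsilon'\quad(k\text{ even}),
\end{equation}
where
\[
c_1=-\sqrt{\lambda_3/\lambda_1},\quad c_3=\sqrt{\lambda_1/\lambda_3},\quad c_2=-\sqrt{\lambda_4/\lambda_2},\quad c_4=\sqrt{\lambda_2/\lambda_4}.
\]
The conditions $\Vert p_k\Vert=1$ amount to $2\langle m,\upsilon\rangle=-(c_1+c_3)\rho$ and $2\langle m,\upsilon'\rangle=-(c_2+c_4)\rho$. Hence, for small $\rho_0$, the part of $Z$ with $0<\rho\leq\rho_0$ has coordinates $(n,e,\rho,\psi)$. Here $n=m/\Vert m\Vert$, the unit vector $e\in T_nS^2$ points along the projection of $\upsilon$, and $\psi\in[-\pi,\pi]/(2\pi)$ is the angle from $e$ to the projection of $\upsilon'$. The point $p$ depends smoothly on these coordinates up to $\rho=0$, and
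\[
\upsilon=e+O(\rho),\qquad \upsilon'=e^{i\psi}\cdot e+O(\rho).
\]
The group $\SO(3)$ acts simply transitively on the pairs $(n,e)$, and it fixes $\rho$ and $\psi$.

On $L_\alpha$ we have $\rho=\sin(r)\sqrt{1-|\zeta_0|^2}$. As $r\to0$, the angle $\psi$ tends to the angle $\beta\in(0,\pi)$ from $\zeta_3-\zeta_1$ to $\zeta_4-\zeta_2$. Reflection in the horizontal plane replaces $r$ by $\pi-r$ and $\psi$ by $-\psi$. Fix $\beta'\in(\beta,\pi)$. If $\rho_0$ is small, the two ends of $L_\alpha$ project to graphs $\psi=\pm\psi_\alpha(\rho)$ over $(0,\rho_0]$, with $\beta/2<\psi_\alpha<\beta'$.

Let $0<\delta\ll\rho_0$. Delete the parts of these graphs with $\rho<2\delta$, and join what remains smoothly by an embedded arc in $\{\delta\leq\rho\leq2\delta,\ |\psi|\leq\beta'\}$. Choose the arc so that its part with $|\psi|\leq\beta/2$ is the segment $\rho=\delta$. Taking the corresponding orbits, we obtain a closed embedded Lagrangian
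\[
L\cong\SO(3)\times S^1,\qquad L\subset Z.
\]

\subsection{Holomorphic discs}
Put $q_k=s_kp_k$. The antipodal map reverses the area form and commutes with rotations. So in the variables $q_k$, the manifold $X$ is $(\mathbb{CP}^1)^4$ with a product K\"ahler form, and $\Phi=\sum\lambda_kq_k$. Let $J$ be this complex structure. The action of $\SO(3)$ extends to the diagonal action of $G=\mathrm{PSL}_2(\C)$.

Every non-constant $J$-holomorphic sphere has Chern number at least $2$. A holomorphic disc with boundary on $\gamma$ has Maslov index $2(d+d')$, where $d,d'\geq0$ are its degrees over the two components of $S^2\setminus\gamma$. Hence every non-constant $J$-holomorphic disc on $\T$ has Maslov index at least $2$. Those of index $2$ are constant in three factors and a Riemann map in the remaining one. They are regular, since their bundle pairs split into lines of non-negative Maslov index. There are eight families, and each family has exactly one disc through each point of $\T$. We need a similar lower bound for $L$.

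\begin{prop}\label{positive}
Every non-constant $J$-holomorphic disc with boundary on $L$ has Maslov index at least $2$.
\end{prop}
\begin{proof}
The points $q_1,\dots,q_4$ are distinct on $L$. Indeed, $\rho>0$ gives $p_1\neq p_3$ and $p_2\neq p_4$. The equality $p_{k+1}=-p_k$ fails when $\rho$ is small, and it fails on $L_\alpha$ because $\zeta_{k+1}\neq-\zeta_k$.

In affine coordinates, put
\[
A=(q_1-q_3)(q_2-q_4),\qquad B=(q_1-q_4)(q_2-q_3),\qquad w=A/B.
\]
The group $G$ acts freely on quadruples of distinct points, and its orbits there are the level sets of the cross-ratio $w\in\C\setminus\{0,1\}$. For such a quadruple $q$ and $0\neq\xi\in\mathfrak{so}(3)$, the function $t\mapsto\langle\Phi(\exp(it\xi)q),\xi\rangle$ has nowhere vanishing derivative. Since $G=\SO(3)\exp(i\,\mathfrak{so}(3))$, each of these $G$-orbits meets $Z$ transversely in at most one $\SO(3)$-orbit. Therefore $w$ embeds the circle $L/\SO(3)$ as a smooth Jordan curve $\Gamma\subset\C\setminus\{0,1\}$.

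Choose $a\in\C$ inside $\Gamma$ and $b\in\C$ outside it. The form
\[
\Upsilon=\frac{dq_1\wedge dq_2\wedge dq_3\wedge dq_4}{(A-aB)(A-bB)}
\]
extends meromorphically to $X$ without zeros. Its polar divisor is $D_a+D_b$, where $D_a=\{A=aB\}$ has degree $(1,1,1,1)$, and this divisor misses $L$.

Contract $dq_1\wedge\dots\wedge dq_4$ with the generators $\sum_kq_k^l\,\partial_{q_k}$, $l=0,1,2$, of the $G$-action. The result is $\pm B^2dw$: both forms annihilate the orbits, and both have $dq_4$-coefficient $\pm(q_1-q_2)(q_1-q_3)(q_2-q_3)$. Thus, on a frame of $TL$ consisting of a fixed basis of $\mathfrak{so}(3)$ and a vector $V$ transverse to the orbits, $\Upsilon$ is a non-zero constant times
\[
\frac{dw(V)}{(w-a)(w-b)}.
\]
This function has winding number zero around $\Gamma$, so the phase of $\Upsilon|_L$ is null-homotopic. It follows, as in \cite[Lemma 3.1]{Aur}, that a disc $u$ on $L$ has Maslov index
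\[
\mu(u)=2\,u\cdot(D_a+D_b).
\]

Suppose $u$ is holomorphic and $\mu(u)<2$. By positivity of intersections, $u$ misses $D_a$ and $D_b$ for all choices of $a$ and $b$. Then $w\circ u$ is a holomorphic map with values in $\Gamma\cup\{\infty\}$, so it is a constant in $\Gamma$. Hence $u$ lies in one free $G$-orbit, with boundary in one $\SO(3)$-orbit. Since $\pi_2(G,\SO(3))=0$, the disc has area zero and is constant.
\end{proof}

\subsection{Two circles of intersection}
Let $\ell$ be the length of $\gamma$. Choose coordinates $(\sigma,\eta)\in\R/\ell\Z\times(-\eta_0,\eta_0)$ near $\gamma$ in which $\gamma=\{\eta=0\}$, the area form is $d\sigma\wedge d\eta$, and $\partial_\sigma,\partial_\eta$ are orthonormal along $\gamma$. Near $\T$ we have $\Omega=-d\Lambda$, where $\Lambda=\sum s_k\lambda_k\eta_k\,d\sigma_k$. A function $f$ on $\T$ with small derivative defines a Lagrangian torus
\[
\T(f)=\{s_k\lambda_k\eta_k=\partial f/\partial\sigma_k\text{ for all }k\},
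\]
which is Hamiltonian isotopic to $\T$. Fix a Morse function $F$ on $\R/\ell\Z$ with two critical points.

\begin{prop}\label{circles}
If $\rho_0$ and then $\delta$ are chosen small enough, there is a function $f$ with the following properties.
\begin{enumerate}
\item[(i)] The torus $\T_0=\T(f)$ meets $L$ cleanly in two circles $C_+$ and $C_-$. Each has $\sigma_4$ as a coordinate and represents $(1,1,1,1)\in H_1(\T)=\Z^4$.
\item[(ii)] For small $\eps>0$, the torus $\T_\eps=\T(f-\eps\lambda_4F(\sigma_4))$ meets $L$ transversely in four points, the critical points of $F(\sigma_4)$ on $C_\pm$. The two maxima have the same intersection sign, and the two minima have the opposite sign.
\end{enumerate}
\end{prop}
\begin{proof}
Consider a point of $Z$ with $0<\rho\leq\rho_0$ and $n$ near $\gamma$. Write $(\sigma,\rho\nu)$ for the coordinates of $n$, and $\chi$ for the angle from $\partial_\sigma$ to $e$. Put $\chi_k=\chi$ for odd $k$ and $\chi_k=\chi+\psi$ for even $k$. For bounded $\nu$, equation \eqref{chords} gives
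\begin{equation}\label{expand}
\frac{\sigma_k-\sigma}{\rho}=c_k\cos\chi_k+O(\rho),\qquad \frac{\eta_k}{\rho}=\nu+c_k\sin\chi_k+O(\rho).
\end{equation}
Both quotients are smooth functions of $(\sigma,\nu,\chi,\psi,\rho)$ up to $\rho=0$.

We first locate the points of $L$ at which all $\eta_k$ are $O(\delta^2)$. The compact set $L_\alpha\cap\{\rho\geq\rho_0\}$ misses $\T$, so for small $\delta$ these points have $\delta\leq\rho\leq\rho_0$. Then $\nu$ is bounded, and \eqref{expand} shows that $\sin\chi$ and $\sin(\chi+\psi)$ are $O(\rho)$. Hence $\sin\psi=O(\rho_0)$. Since $|\psi|\leq\beta'<\pi$, a small enough $\rho_0$ forces $|\psi|<\beta/2$, and therefore $\rho=\delta$. We conclude that such points satisfy
\begin{equation}\label{located}
\rho=\delta,\qquad |\psi|<\beta/2,\qquad \sigma_3-\sigma_1=\pm(c_3-c_1)\delta+O(\delta^2).
\end{equation}
Note that $c_3-c_1\geq2$.

On the connected piece of $L$ with $|\psi|<\beta/2$ and $\nu$ bounded, we use the coordinates $(\sigma,\nu,\chi,\psi)$ and solve $\eta_1/\delta=\eta_2/\delta=\eta_3/\delta=0$. At $\delta=0$ the solutions are $\nu=\psi=0$ and $\chi\in\{0,\pi\}$. The Jacobian with respect to $(\nu,\chi,\psi)$ at these solutions is
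\begin{equation}\label{jacobian}
-c_2(c_3-c_1)\cos\chi\cos(\chi+\psi)=-c_2(c_3-c_1)>0.
\end{equation}
So for small $\delta$ the solutions form two transversely cut out circles $C_+$ and $C_-$. They are graphs over $\sigma$ that lie within $O(\delta)$ of $(\nu,\chi,\psi)=(0,0,0)$ and $(0,\pi,0)$ respectively. On each we have $d\sigma_4/d\sigma>0$, so we can write $\eta_4=h_\pm(\sigma_4)$.

We claim that $h_\pm=O(\delta^3)$. Extend $\eta$ smoothly to a neighborhood of $\gamma$ in $\R^3$, and expand it about $m$ using \eqref{chords}. We have $\lambda_1c_1+\lambda_3c_3=0$ and $\lambda_1c_1^2+\lambda_3c_3^2=1$, and likewise for the even indices. Thus, on $C_\pm$,
\[
-\lambda_4h_\pm=\sum s_k\lambda_k\eta(p_k)=\frac{\delta^2}{2}\big(\Hess_m\eta(\upsilon,\upsilon)-\Hess_m\eta(\upsilon',\upsilon')\big)+O(\delta^3).
\]
The claim follows because $\upsilon-\upsilon'=O(\delta)$ there.

Next we claim that $\oint h_\pm\,d\sigma_4=0$, or equivalently $\int_{C_\pm}\Lambda=0$. Within $L$, deform $C_\pm$ to the loop with $\nu=\psi=0$ and $\chi=0$ or $\pi$. Then let $\rho$ decrease to $0$. This second deformation takes place in $\{\psi=0\}\subset Z$, which is also Lagrangian. The period of $\Lambda$ is therefore unchanged, and the limiting loop lies in $\T$, where $\Lambda=0$.

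It follows that $h_\pm=H_\pm'$ for periodic functions $H_\pm=O(\delta^3)$. Let $\vartheta$ be a function of $\sigma_3-\sigma_1$ with values in $[0,1]$ and derivative $O(1/\delta)$, equal to $1$ on $[\delta,\ell/3]$ and to $0$ on $[-\ell/3,-\delta]$. Define
\[
f=-\lambda_4\big(\vartheta H_+(\sigma_4)+(1-\vartheta)H_-(\sigma_4)\big).
\]
Then $df=O(\delta^2)$. For $0\leq\eps\leq\delta^2$, every point of $\T_\eps\cap L$ therefore satisfies \eqref{located}, so $\vartheta$ is constant near it. There $\T_\eps$ is given by
\[
\eta_1=\eta_2=\eta_3=0,\qquad \eta_4-h_\pm(\sigma_4)-\eps F'(\sigma_4)=0,
\]
with the sign from \eqref{located}. The first three equations cut out $C_\pm$ transversely in $L$, and on $C_\pm$ the last one reads $\eps F'(\sigma_4)=0$. This proves (i) and identifies the points in (ii).

Finally, $\T_\eps$ is co-oriented by its four global defining functions. Up to one overall sign, the sign of an intersection point is that of their Jacobian with respect to $(\sigma,\nu,\chi,\psi)$. Replace $\partial_\sigma$ by the tangent vector to $C_\pm$; the matrix becomes block triangular. Up to the overall sign and positive factors, its determinant is the product of $F''(\sigma_4)$ with \eqref{jacobian}. Since \eqref{jacobian} has the same sign on both circles, (ii) follows.
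\end{proof}

\subsection{The square of the Floer differential}
Let $\phi_t$ be a Hamiltonian isotopy from the identity with $\phi_1(\T)=\T_\eps$, depending continuously on $\eps\geq0$, and put $J_t=(\phi_{1-t})_*J$. A \emph{strip} is a map $u\colon\R\times[0,1]\to X$ of finite area with
\[
\partial_su+J_t\,\partial_tu=0,\qquad u(s,0)\in\T_\eps,\qquad u(s,1)\in L.
\]
For $\eps>0$, perturb $J_t$ slightly for $0<t<1$ so that all strips are regular \cite{FHS}. We only consider strips of area at most $4\pi$. If the perturbation is small, Gromov compactness shows that non-constant $J_t$-holomorphic spheres of area at most $4\pi$ still have Chern number at least $2$. Since $J_0$ and $J_1$ are unchanged, all non-constant discs on $\T_\eps$ and on $L$ have Maslov index at least $2$.

A non-constant strip has index at least $1$, and each bubble lowers the index by at least $2$. Hence there are finitely many strips of index $1$, up to translation, within our area bound. Both Lagrangians are orientable, so these strips join intersection points of opposite signs.

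Denote the maxima in Proposition \ref{circles} by $x_\pm$ and the minima by $y_\pm$. Join each of them to a base point by a path in $\T_\eps$. The boundary arc of a strip $u$ on $\T_\eps$ then determines a class $v(u)\in H_1(\T_\eps)=\Z^4$, which is additive under concatenation. We give $u$ the weight $T^{\area(u)}z^{v(u)}$, where $T$ is a formal variable and $z^v=z_1^{v_1}\cdots z_4^{v_4}$. For $i,j\in\{+,-\}$, let $M_{ij}$ be the weighted count over $\F_2$ of the index one strips from $x_i$ to $y_j$. Let $N_{ij}$ be the same count from $y_i$ to $x_j$.

We use the following theorem of Po\'zniak \cite[Theorem 3.4.11]{Poz}; see also \cite[Section 3]{Sei}. Suppose two Lagrangians meet cleanly along a compact connected manifold $C$. After a small generic perturbation, the intersection points and index one strips near $C$ form a complex over $\F_2$ with homology $H_*(C;\F_2)$. The statement involves only a neighborhood of $C$.

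\begin{lem}\label{local}
Take $\eps$ and the perturbation small enough, and exchange the letters $x$ and $y$ if necessary. Then there is $a_*>0$ such that
\[
M=T^{a_*}\diag(M_+,M_-)+\text{higher powers of }T,
\]
where $M_\pm\in\F_2[z_1^{\pm1},\dots,z_4^{\pm1}]$ are non-zero multiples of $1+z_1z_2z_3z_4$.
\end{lem}
\begin{proof}
Fix small disjoint tubular neighborhoods $U_\pm$ of $C_\pm$. There is $\hbar\in(0,4\pi)$ such that, for all small $\eps$ and all small perturbations, every strip of area at most $\hbar$ lies in $U_+$ or $U_-$. Otherwise, strips of area tending to zero would converge, near a point mapped outside $U_+\cup U_-$, to a constant in $\T_0\cap L$.

The form $\Lambda$ restricts to $d(f-\eps\lambda_4F)$ on $\T_\eps$. It is exact on $L\cap U_\pm$, with a primitive that agrees with $f$ on $C_\pm$. By Stokes' theorem, every non-constant strip in $U_\pm$ has area
\[
a_*=\eps\lambda_4(\max F-\min F).
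\]
Moreover, these strips run either from the maximum to the minimum on both circles, or the other way on both. Name the points so that they run from $x_\pm$ to $y_\pm$, and take $\eps$ so small that $a_*<\hbar$. This gives the stated form of $M$.

The classes $v(u)$ of two strips in $U_\pm$ differ by a multiple of $[C_\pm]=(1,1,1,1)$. So $M_\pm$ is a monomial times $\mu_\pm(z_1z_2z_3z_4)$, for some $\mu_\pm\in\F_2[\tau^{\pm1}]$. By Po\'zniak's theorem, the local complex with two generators has two-dimensional homology; hence $\mu_\pm(1)=0$. Now apply the same theorem in the connected double cover of $U_\pm$. The lifted complex has four generators, its differential is multiplication by $\mu_\pm$ on $\F_2[\tau]/(\tau^2-1)$, and its homology is again two-dimensional. Hence $\mu_\pm\neq0$.
\end{proof}

The eight families of Maslov index two discs on $\T_\eps$ have total weight
\[
W=\sum_{k=1}^4\big(T^{\lambda_kA_k}z_k+T^{\lambda_k(4\pi-A_k)}z_k^{-1}\big),
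\]
where each $A_k$ is the area of one of the components of $S^2\setminus\gamma$. All the exponents of $T$ are less than $4\pi$.

\begin{lem}\label{square}
Modulo powers $T^a$ with $a>4\pi$, the matrix $NM-W\cdot I$ is diagonal and its entries do not involve $z$.
\end{lem}
\begin{proof}
This is the argument of \cite{Oh}; the role of monotonicity there is played by our area bound and our lower bounds on the indices of bubbles. Fix $a\leq4\pi$ and $v\in\Z^4$, and assume that $i\neq j$ or $v\neq0$. The strips of index $2$ from $y_i$ to $y_j$ with weight $T^az^v$ form a one-manifold modulo translation. By the index bounds, each of its ends converges to a configuration of one of two kinds.

The first kind is a broken pair of index one strips. By Proposition \ref{circles}(ii), the middle point is $x_+$ or $x_-$, so these pairs are counted by the coefficient of $T^az^v$ in $(NM)_{ij}$.

The second kind is a constant strip with one disc of Maslov index $2$ attached, and it requires $i=j$. The disc cannot lie on $L$, since that would give $v=0$. So it is one of the eight discs on $\T_\eps$ through $y_i$, and these are counted by $W$. They are regular, and the boundary evaluation map of each family is a diffeomorphism onto $\T_\eps$.

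By gluing, each configuration of either kind is the limit of exactly one end. The number of ends is even, so $NM$ and $W\cdot I$ have the same coefficient of $T^az^v$ in the entry $(i,j)$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{sphere}]
By Lemma \ref{square}, the matrix $NM$ has a non-zero term $T^a$ with $a<4\pi$. In particular $N\neq0$; let $T^bN_0$ be its term of lowest order. By Lemma \ref{local}, the term of lowest order in $NM$ is
\[
T^{b+a_*}N_0\diag(M_+,M_-).
\]
It is non-zero because Laurent polynomials form a domain, and so $b+a_*<4\pi$. Some entry of its coefficient is thus a non-zero multiple of $1+z_1z_2z_3z_4$.

By Lemma \ref{square}, that entry is a sum of distinct monomials among $1,z_1^{\pm1},\dots,z_4^{\pm1}$. These nine monomials remain distinct when we impose $z_1z_2z_3z_4=1$. So no non-empty sum of them is divisible by $1+z_1z_2z_3z_4$, and we have a contradiction.
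\end{proof}

\section{Inscriptions in Variable Curvature}
\subsection{The three exceptional angles}
Feller and Golla proved that if $n$ is not a square, then the knot $\{(e^{it},e^{2int})\}\subset(\C\cup\{\infty\})\times S^1$ bounds no locally flat M\"obius band in $D^3\times S^1$ \cite[Theorem 1.2]{FG}. We combine this with Hugelmeyer's construction \cite{Hug}.

\begin{prop}\label{three}
Every smooth Jordan curve $\gamma$ in a Cartan--Hadamard surface $\Sigma$ inscribes rectangles of types $\pi/3$, $\pi/2$, and $2\pi/3$.
\end{prop}
\begin{proof}
Identify $\Sigma$ with $\C$ by a diffeomorphism, and choose a unitary trivialization of $T\Sigma$. The map $(x,v)\mapsto(\exp(x,v),\exp(x,-v))$ is a diffeomorphism $T\Sigma\to\Sigma\times\Sigma$. For $n\in\{2,3\}$, send an unordered pair of distinct points of $\gamma$ to
\[
\big(x,\ (v/|v|)^{2n},\ |v|\big)\in\C\times S^1\times(0,\infty).
\]
This is an immersion of an open M\"obius band. It is injective unless $\gamma$ inscribes a rectangle of type $j\pi/n$ with $0<j<n$.

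Suppose it is injective. For small $\eps$, the part with $|v|\geq\eps$ is a compact M\"obius band properly embedded in $\C\times S^1\times[\eps,\infty)$. Its boundary is $C^1$-close to $(\gamma(t),E(t)^{2n})$, where $E$ is the unit tangent. With the positive orientation of $\gamma$, the map $E$ has degree one, so this knot is isotopic to $(e^{it},e^{2int})$. Embedding $\C\times[\eps,\infty)$ in $D^3$ contradicts the theorem above. Finally, a rectangle of type $\theta$ has type $\pi-\theta$ after relabeling.
\end{proof}

\subsection{Perturbing a geodesic circle}
Let $K$ be the curvature of $\Sigma$. Fix $x_0\in\Sigma$, and identify $T_{x_0}\Sigma$ with $\C$. Along the geodesic $\exp(x_0,se^{it})$, let $C$ and $S$ solve $y''+Ky=0$ with $C(0)=S'(0)=1$ and $C'(0)=S(0)=0$. For small $r>0$, define
\[
j_r(t)=C(r)/S(r),\qquad k_r(t)=j_r(t)+j_r(t+\pi).
\]
In constant curvature, $k_r$ is independent of $t$. The next lemma gives the converse.

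\begin{lem}\label{jacobi}
If $K$ is not constant, then we can choose $x_0$ and the origin of the angle $t$ so that
\[
k_r(t)=A_r+B_r\big(\cos 2t+o(1)\big)\quad\text{as } r\to0,
\]
uniformly in $t$, where $A_r$ and $B_r\neq0$ depend only on $r$.
\end{lem}
\begin{proof}
Let $K_l$ be the $l$th derivative of $K$ along the geodesic at $s=0$. It is multiplied by $(-1)^l$ when $t$ is replaced by $t+\pi$. Expanding $C$ and $S$ in Taylor series gives
\[
\frac{k_r}{2}=\frac1r-\frac{K_0}{3}r-\Big(\frac{K_2}{60}+\frac{K_0^2}{45}\Big)r^3-\Big(\frac{K_4}{2520}+\frac{17K_1^2}{5040}+c'K_0K_2+c''K_0^3\Big)r^5+O(r^6),
\]
with universal constants $c',c''$. Scaling determines which monomials occur. The coefficients of $K_1^2$ and $K_4$ can be read off from the following two cases:
\begin{align*}
K(s)=s:&\quad C=1-\tfrac{s^3}{6}+\tfrac{s^6}{180}+\cdots,\quad S=s-\tfrac{s^4}{12}+\tfrac{s^7}{504}+\cdots;\\
K(s)=s^4:&\quad C=1-\tfrac{s^6}{30}+\cdots,\quad S=s-\tfrac{s^7}{42}+\cdots.
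\end{align*}

If $\Hess K$ is not a multiple of the metric at some point, take that point as $x_0$. Then $K_2$ is a non-constant quadratic form in $e^{it}$, and the $r^3$ term proves the lemma.

Otherwise $\Hess K$ is everywhere a function $\varphi$ times the metric. The identity $\operatorname{div}\Hess K=d\Delta K+K\,dK$ gives $d\varphi=-K\,dK$. Along every unit speed geodesic we get $K''=\varphi$ and $K'''=-KK'$. So $K_2$ is independent of $t$, and $K_4=-K_1^2-K_0K_2$. The first term of $k_r/2$ that depends on $t$ is then $-K_1^2r^5/336$. Choose $x_0$ with $dK\neq0$, so that $K_1^2$ is a non-constant quadratic form in $e^{it}$.
\end{proof}

Fix $\theta\in(0,\pi)$, and let $h$ and $g$ be smooth functions with $h(t+\pi)=-h(t)$ and $g(t+\pi)=g(t)$. In geodesic polar coordinates $(R,t)$ about $x_0$, consider the Jordan curves
\[
\gamma_\eps=\{R=r+\eps h(t)+\eps^2g(t)\}.
\]
Define
\[
b_+(t)=\frac{h(t+\theta)-\cos(\theta)h(t)}{\sin\theta},\qquad b_-(t)=\frac{\cos(\theta)h(t)-h(t-\theta)}{\sin\theta},\qquad E_\pm=k_r\Big(h'b_\pm-\frac{b_\pm^2}{2}\Big).
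\]
The functions $E_\pm$ have period $\pi$.

\begin{lem}\label{second}
There is $r_0>0$, independent of $h$ and $g$, such that the following holds for $r<r_0$. If
\begin{equation}\label{obstruction}
E_+(t)-E_-(t+\theta)+2g(t)-2g(t+\theta)
\end{equation}
is nowhere zero, then for small $\eps>0$ the curve $\gamma_\eps$ inscribes no rectangle of type $\theta$ with minimizing diagonals.
\end{lem}
\begin{proof}
A rectangle in $\gamma_\eps$ with minimizing diagonals has radius $\rho\leq r+O(\eps)$ and center $x=\exp(x_0,w)$ with $|w|\leq2r+O(\eps)$. Identify $T_x\Sigma$ with $\C$ by parallel transport along the radial geodesic. The vertices are $p(\tau)=\exp(x,\rho e^{i\tau})$ for $\tau\in\{t,t+\theta,t+\pi,t+\pi+\theta\}$. At $(w,\rho)=(0,r)$, the function $R(p(\tau))$ has differential $d\rho+\langle dw,e^{i\tau}\rangle$. Hence the values of $R$ at three of the vertices are local coordinates for $(w,\rho)$.

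If $r$ is small, every such rectangle in $\gamma_0$ has $(w,\rho)=(0,r)$. To see this, magnify by $1/r$ and let $r\to0$. By Lemma \ref{shrink}, the rectangles subconverge to a Euclidean rectangle in the unit circle, so $(w/r,\rho/r)\to(0,1)$. The inverse function theorem applies uniformly to the magnified metrics, and it forces equality.

Now fix such an $r$, and suppose there are rectangles in $\gamma_\eps$ for a sequence $\eps\to0$. By Lemma \ref{shrink} and the last paragraph, $(w,\rho)\to(0,r)$. Our local coordinates then give $(w,\rho-r)=O(\eps)$. Put $a=\langle w,e^{i\tau}\rangle$ and $b=\langle w,ie^{i\tau}\rangle$. The polar coordinates of $p(\tau)$ are
\[
\rho+a+\tfrac12j_r(\tau)b^2+O(\eps^3)\qquad\text{and}\qquad\tau+j_r(\tau)b+O(\eps^2).
\]
For the first, expand the distance to $p(\tau)$ along the geodesic from $x$ to $x_0$. The first variation is $a$. The Hessian vanishes in the direction of $p(\tau)$, and it equals $j_r(\tau)+O(\eps)$ in the normal direction, since $C-j_r(\tau)S$ is the Jacobi field with values $1$ at $0$ and $0$ at $r$. For the second, varying $w$ moves $p(\tau)$ along a Jacobi field with normal component $bC(r)$, while $\partial_t$ has length $S(r)$.

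When $\tau$ increases by $\pi$, the quantities $a,b,h,h'$ change sign. The conditions $p(\tau),p(\tau+\pi)\in\gamma_\eps$ thus read
\begin{align*}
\rho-r+a+\tfrac12j_r(\tau)b^2&=\eps h(\tau)+\eps h'(\tau)j_r(\tau)b+\eps^2g(\tau)+O(\eps^3),\\
\rho-r-a+\tfrac12j_r(\tau+\pi)b^2&=-\eps h(\tau)+\eps h'(\tau)j_r(\tau+\pi)b+\eps^2g(\tau)+O(\eps^3).
\end{align*}
Their difference gives $\langle w,e^{i\tau}\rangle=\eps h(\tau)+O(\eps^2)$ for both $\tau=t$ and $\tau=t+\theta$. Solving for $w$, we find $b=\eps b_+(t)+O(\eps^2)$ when $\tau=t$, and $b=\eps b_-(t+\theta)+O(\eps^2)$ when $\tau=t+\theta$. Their sum now gives
\[
\frac{2(\rho-r)}{\eps^2}=E_+(t)+2g(t)+O(\eps)=E_-(t+\theta)+2g(t+\theta)+O(\eps).
\]
So \eqref{obstruction} is $O(\eps)$ at some point, and letting $\eps\to0$ produces a zero.
\end{proof}

\subsection{Averaging the obstruction}
For a continuous function $E$ of period $\pi$, let $\mathcal AE(t)$ be its average over the closure of $\{t+l\theta:l\in\Z\}$ in $\R/\pi\Z$. The operator $\mathcal A$ does not increase the supremum norm. It fixes $e^{2imt}$ if $m\theta\in\pi\Z$, and kills it otherwise. In the latter case $e^{2imt}$ is a multiple of $e^{2imt}-e^{2im(t+\theta)}$. Approximating by trigonometric polynomials, we see that $g$ can be chosen to make \eqref{obstruction} as close as we like to
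\begin{equation}\label{average}
\mathcal A(E_+-E_-)=\mathcal A(k_rY_h),\qquad Y_h=(b_+-b_-)\Big(h'-\frac{b_++b_-}{2}\Big).
\end{equation}

\begin{lem}\label{choice}
If $\theta\notin\{\frac\pi3,\frac\pi2,\frac{2\pi}3\}$, there is an $h$ for which $\mathcal AY_h=0$ and $\mathcal A(\cos(2t)Y_h)$ is nowhere zero.
\end{lem}
\begin{proof}
The two factors of $Y_h$ are linear in $h$. They multiply $e^{int}$ by $P_n$ and $iQ_n$ respectively, where
\[
P_n=\frac{2(\cos n\theta-\cos\theta)}{\sin\theta},\qquad Q_n=n-\frac{\sin n\theta}{\sin\theta}.
\]
Note that $P_3=-4\sin2\theta\neq0$. Take $h=\cos(nt)+c\sin((n+2)t)$ with $n\geq3$ odd and $c\neq0$, and put $D=P_nQ_{n+2}-P_{n+2}Q_n$. Then
\begin{align*}
2Y_h={}&-P_nQ_n\sin(2nt)+cD\cos(2t)+c(P_nQ_{n+2}+P_{n+2}Q_n)\cos(2(n+1)t)\\
&+c^2P_{n+2}Q_{n+2}\sin(2(n+2)t).
\end{align*}

Suppose $\theta/\pi$ is irrational, so that $\mathcal A$ is the mean. Then $\mathcal AY_h=0$ and $\mathcal A(\cos(2t)Y_h)=cD/4$. Along a sequence of odd $n\to\infty$ with $n\theta\to\theta$ modulo $2\pi$, we have $D/n\to-P_3$. Hence we can arrange $D\neq0$.

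Suppose $\theta=\pi p/q$ in lowest terms, so that $q\geq4$. Now $\mathcal A$ keeps $e^{2imt}$ exactly when $q$ divides $m$. Take $n=2q+1$. Then $P_n=0$ and $D=-2qP_3\neq0$. The three remaining terms of $Y_h$ have $m\equiv\pm1,\pm2,\pm3$ modulo $q$, so $\mathcal AY_h=0$. After multiplication by $\cos 2t$, the terms linear in $c$ are the constant $cD/4$ and modes with $m\equiv\pm1,\pm2,\pm3$. Therefore $\mathcal A(\cos(2t)Y_h)=cD/4+O(c^2)$, which is nowhere zero for small $c$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{variable}]
For (a), choose $x_0$ by Lemma \ref{jacobi} and $h$ by Lemma \ref{choice}. Then
\[
\mathcal A(k_rY_h)=B_r\big(\mathcal A(\cos(2t)Y_h)+o(1)\big)
\]
is nowhere zero for all small $r$. By \eqref{average}, we can choose $g$ so that \eqref{obstruction} is nowhere zero. Lemma \ref{second} then provides the required curves. Part (b) follows from (a) and Proposition \ref{three}.
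\end{proof}

\section{Conclusion}
We close with the limits of these results.

The proof of Theorem \ref{sphere} uses the tangent lines of $\gamma$ to describe the intersections near the degenerate quadrilaterals, and we prove nothing for curves that are not $C^1$. For continuous curves, even the square is an open problem in the plane. For rectifiable planar curves, all rectangles are known \cite{AI}. So the following question, anticipated in \cite{NS}, is the natural next step.
\begin{que}
Does every rectifiable Jordan curve in $S^2$ or $\mathbb H$ inscribe rectangles of all types?
\end{que}

As in \cite{NS}, Definition \ref{def} allows any radius in $(0,\pi)$ on the sphere. A quadrilateral of radius greater than $\pi/2$ has the mirror type when seen from its nearer center. This makes no difference for rectangles or isosceles trapezoids, but for other types our proof does not control which of the two centers is nearer. We also note that the proof avoids, and does not answer, the question in \cite{NS} on Maslov numbers of tori in non-monotone $S^2\times S^2$.

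Finally, the counterexamples in Section 3 rely on the central symmetry of a rectangle, which makes the first order obstruction vanish for every odd perturbation $h$. Other quadrilaterals need a different construction.
\begin{que}
Is there a type other than a rectangle that inscribes in every smooth Jordan curve of every Cartan--Hadamard surface?
\end{que}

\end{document}
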